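\documentclass[10pt,a4paper]{article}

\usepackage{a4wide}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\Ad}{Ad}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\tM}{\widetilde{M}}
\newcommand{\hr}{\hat{\rho}}

\begin{document}

\title{On Anosov diffeomorphisms with global product\\ structure and linear fundamental group}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Every Anosov diffeomorphism is conjectured to be topologically conjugate to an affine map of an infra-nilmanifold. A key step in the classical cases is global product structure, the property that each stable leaf meets each unstable leaf exactly once in the universal cover. This property was known to suffice under polynomial bounds on the intersection points, or when the fundamental group is already virtually nilpotent. We prove that an Anosov diffeomorphism is conjugate to such an affine map if and only if it has global product structure and the fundamental group is linear over some field. For an arbitrary fundamental group, we show that global product structure makes every linear quotient virtually nilpotent and rules out non-elementary actions on hyperbolic spaces. The proof builds nilpotent quotients from invariant metrics on the space of stable leaves, and controls what remains by intersecting two extremal leaves.
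\end{abstract}

\section{Introduction}

Expanding maps and Anosov diffeomorphisms are the basic examples of dynamical systems that are hyperbolic on a whole closed manifold. The problem of classifying them goes back to S.~Smale and J.~Franks \cite{smale,franks}. Up to topological conjugacy, all known examples are affine maps of infra-nilmanifolds, and it is conjectured that there are no others. The goal of this paper is to prove this conjecture for Anosov diffeomorphisms with global product structure on manifolds with linear fundamental group. Both hypotheses are necessary for the conclusion, so this characterizes the algebraic examples in every dimension.

For expanding maps the classification was completed by M.~Gromov \cite{gromov}, starting from the fact that the fundamental group has polynomial growth. No such growth bound is known for Anosov diffeomorphisms. Nor can one hope to produce an expanding map on the same manifold, as the $12$-dimensional examples of J.~Der\'e and T.~Witdouck \cite{dw} show. The classical theorems concern codimension one \cite{franks,newhouse}, infra-nilmanifolds \cite{manning} and pinched spectrum \cite{bm}. A key step in these results is \emph{global product structure}: in the universal cover, every unstable leaf meets every stable leaf in exactly one point. Whether this property alone suffices was left open by A.~Hammerlindl \cite{ham}, who proved that it does when the distances along the leaves from $x$ and $y$ to the intersection point of their leaves are polynomially bounded in the distance between $x$ and $y$. Without such a bound, it suffices when the fundamental group is virtually nilpotent, by M.~Brin and A.~Manning \cite{bm} and, for Smale spaces, by V.~Nekrashevych \cite{nek}. In the other direction, D.~Zhang \cite{zhang} excluded global product structure for transitive Anosov diffeomorphisms of a product of two hyperbolic surfaces that are homotopic to a product of pseudo-Anosov maps.

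Our main result, Theorem \ref{thm:main}, assumes no bound on the intersection points. It states that an Anosov diffeomorphism with global product structure is conjugate to an affine map of an infra-nilmanifold as soon as the fundamental group is linear over some field. The same conclusion holds if every essential loop is stretched exponentially, or if the leaves of just one of the two foliations are polynomially distorted. All of this follows from Theorem \ref{thm:structure}, which needs no hypothesis on the group: under global product structure, the fundamental group is virtually nilpotent modulo a finitely generated characteristic subgroup that has no infinite linear quotient and no non-elementary action on a hyperbolic space. We do not prove that this subgroup is always trivial, nor that global product structure always holds, so the conjecture itself remains open.

The proof is an induction over certain invariant subsets of the universal cover, which we call blocks. They are instances of the splittings of Smale spaces in \cite{nek}. In Section \ref{sec:blocks} we show that a subadditive function on the fundamental group which grows slowly under the dynamics satisfies a strong inequality. It is obtained by choosing two extremal leaves, in the manner of Ekeland's variational principle \cite{ekeland}, and letting them intersect. Section \ref{sec:metrics} treats exponential growth. There we rescale the word metric as F.~Paulin did for hyperbolic groups \cite{paulin}, using a series of the kind introduced by S.~Patterson \cite{patterson}. The new point is that global product structure forces the limit to be locally compact and finite dimensional, so that Hilbert's fifth problem applies as in \cite{gromov}. Section \ref{sec:fibers} shows that the fibers of the semiconjugacy of Franks are again blocks and bounds the length of the induction. The main results are then proved in Section \ref{sec:main}.

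\section{Preliminaries}
\label{sec:prelim}

This section fixes the notation and states the results that we quote. The first part concerns Anosov diffeomorphisms and the second part concerns groups.

\subsection{Global product structure}

An \emph{infra-nilmanifold} is a compact quotient of a simply connected nilpotent Lie group by a discrete group of affine isometries acting freely, see \cite{dekimpe}. We call an Anosov diffeomorphism \emph{algebraic} if it is topologically conjugate to a hyperbolic affine map of an infra-nilmanifold.

Let $f$ be a $C^1$ Anosov diffeomorphism of a closed connected manifold $M$, with universal cover $\tM$ and deck group $\Gamma$. We write $W^u(x)$ and $W^s(x)$ for the lifted unstable and stable leaves through $x\in\tM$. The distance in $\tM$ is denoted by $d$, and the distances along the leaves by $d^u$ and $d^s$.

\begin{definition}
The map $f$ has \emph{global product structure} if $W^u(x)\cap W^s(y)$ is a single point for all $x,y\in\tM$. This point is denoted by $[x,y]$.
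\end{definition}

The following theorem is due to Brin and Manning \cite{bm}. It is stated in this generality in \cite[Section 2]{ham}, see also \cite{nek}.

\begin{theorem}
\label{thm:bm}
An Anosov diffeomorphism with global product structure and virtually nilpotent fundamental group is algebraic.
\end{theorem}

From now on $f$ has global product structure. Our task is to study $\Gamma$, so we may replace $f$ by an iterate that has a fixed point. We choose a lift to $\tM$ fixing a point $o$ and denote it by $f$ as well. It induces the automorphism $\varphi(\gamma)=f\gamma f^{-1}$ of $\Gamma$. For an adapted metric there are constants $1<\lambda\leq\mu$ with
\[
\lambda\, d^u(x,y)\leq d^u(fx,fy)\leq \mu\, d^u(x,y)
\]
whenever $y\in W^u(x)$, and the same holds for $d^s$ and $f^{-1}$. We recall two standard facts.

\begin{lemma}
\label{lem:standard}
\begin{enumerate}[label=(\roman*)]
\item The bracket is continuous and commutes with $f$ and $\Gamma$. There is a function $L$, with $L(r)\to0$ as $r\to0$, such that $d(x,y)\leq r$ implies $d^u(x,[x,y])\leq L(r)$ and $d^s(y,[x,y])\leq L(r)$.
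\item There is a number $q$ such that, for every $\eta>0$, an $\eta$-separated subset of a ball of radius $r\geq1$ in a stable or unstable leaf has at most $C_\eta r^q$ points.
\end{enumerate}
\end{lemma}
\begin{proof}
The intersection $[x,y]$ is transverse, so it persists when $x$ and $y$ move slightly. Together with its uniqueness and the compactness of $M$, this gives (i). For (ii), apply $f^{-n}$ with $n=\lceil\log_\lambda r\rceil$ to a ball in an unstable leaf. The subset becomes an $\eta\mu^{-n}$-separated subset of a ball of radius $1$, so it has at most $C(\mu^n/\eta)^{\dim M}$ points. Stable leaves are treated with $f^n$.
\end{proof}

Nothing is known about the growth of $L(r)$ for large $r$, and we will never use it. By (i) the leaves are closed in $\tM$, and the bracket identifies $\tM$ with $W^s(o)\times W^u(o)$. Hence $\tM$ is contractible and $\Gamma$ is torsion-free.

\subsection{Linear groups and isometry groups}

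Representations are always finite dimensional, over a field of any characteristic. A group is \emph{virtually indicable} if a subgroup of finite index maps onto $\Z$. An infinite finitely generated virtually nilpotent group has this property. We also use that virtually polycyclic groups embed in $\GL_n(\Z)$ for some $n$, see \cite{segal}. The next statement is \cite[Lemma 4.1]{tits}.

\begin{lemma}
\label{lem:tits}
Let $k$ be a finitely generated field and $z\in k^\times$ an element of infinite order. Then $k$ embeds in a local field $\K$ in which $|z|\neq1$.
\end{lemma}

It is used together with the following classical fact.

\begin{lemma}
\label{lem:burnside}
A finitely generated linear group all of whose eigenvalues are roots of unity is virtually unipotent.
\end{lemma}
\begin{proof}
The group lies in $\GL_n(k)$ with $k$ finitely generated, and only finitely many roots of unity have degree at most $n$ over $k$. So on each irreducible constituent over the algebraic closure, the trace takes finitely many values. By Burnside's theorem the image in such a constituent spans the full matrix algebra. As the trace form is non-degenerate, this image is finite. A subgroup of finite index thus acts trivially on all constituents.
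\end{proof}

We need the theorem of Montgomery and Zippin \cite{mz} in the form used in \cite{gromov}.

\begin{theorem}
\label{thm:mz}
Let $Y$ be a finite dimensional, locally compact, connected and locally connected metric space. If $\Isom(Y)$ acts transitively on $Y$, then it is a Lie group.
\end{theorem}

A \emph{hyperbolic space} is a geodesic Gromov hyperbolic metric space, not necessarily proper. An isometric action on it is \emph{non-elementary} if there are two loxodromic elements without a common fixed point at infinity. We include the proof of the following well-known property.

\begin{lemma}
\label{lem:hyperbolic}
Let $\Lambda$ act non-elementarily on a hyperbolic space with base point $z$, and let $\ell(\gamma)$ be the distance from $z$ to $\gamma z$. There is a finite set $F\subset\Lambda$ such that for all $\alpha,\beta\in\Lambda$ some $\gamma\in F$ satisfies $\ell(\alpha\gamma\beta)\geq\ell(\alpha)+\ell(\beta)+4$.
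\end{lemma}
\begin{proof}
Write $(\cdot|\cdot)$ for the Gromov product at $z$ and $\delta$ for the constant in the four point inequality. Take loxodromic elements $g_1,g_2,g_3$ with six distinct fixed points. There is a $K$ such that $(g_i^nz|g_j^nz)\leq K$ for all $i\neq j$ and $n\in\Z$. Fix a large $n$. At most one index $i$ has $(\alpha^{-1}z|g_i^nz)>K+\delta$, and at most one has $(\beta z|g_i^{-n}z)>K+\delta$. Let $\gamma=g_i^n$ for a remaining index. Then $(\gamma z|\gamma\beta z)\geq\ell(\gamma)-K-\delta>K+2\delta$, and hence $(\alpha^{-1}z|\gamma\beta z)\leq K+2\delta$. It follows that
\[
\ell(\alpha\gamma\beta)\geq\ell(\alpha)+\ell(\gamma\beta)-2K-4\delta\geq\ell(\alpha)+\ell(\gamma)+\ell(\beta)-4K-6\delta.
\]
So we can take $F=\{g_1^n,g_2^n,g_3^n\}$.
\end{proof}

\section{Slow functions on blocks}
\label{sec:blocks}

In this section we introduce the objects of our induction and prove the inequality that restricts their representations. For $X\subset\tM$ we write $X^u(x)=X\cap W^u(x)$ and $X^s(x)=X\cap W^s(x)$.

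\begin{definition}
\label{def:block}
A \emph{block} is a pair $(X,\Lambda)$ of a closed set $X\subset\tM$ and a subgroup $\Lambda\leq\Gamma$ with the following properties.
\begin{enumerate}[label=(B\arabic*)]
\item The set $X$ contains $o$, satisfies $f(X)=X$ and is closed under the bracket.
\item The group $\Lambda$ satisfies $\varphi(\Lambda)=\Lambda$ and preserves $X$, with compact quotient.
\item There is an $R$ such that any $x\in X$ and $y\in X^u(x)$ with $d^u(x,y)\leq1$ are joined by a path in $X^u(x)$ of $d^u$-diameter at most $R$. The same holds for the stable leaves.
\end{enumerate}
\end{definition}

The pair $(\tM,\Gamma)$ is a block, and in any block we may replace $\Lambda$ by a $\varphi$-invariant subgroup of finite index. The definition is unchanged if we replace $f$ by $f^{-1}$. Applying powers of $f$ to (B3), we see that any two points of $X^u(x)$ or of $X^s(x)$ are joined by a path in that set, and that the path can be taken small when the points are close. Using the bracket, it follows that $X$ is path connected and that nearby points of $X$ are joined by small paths in $X$.

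Fix a block $(X,\Lambda)$ and a bounded set $D\subset X$ that contains $o$ and exactly one point of each $\Lambda$-orbit. For $x\in X$ we define $\gamma_x\in\Lambda$ by $x\in\gamma_xD$, so that $\gamma_o=1$ and $\gamma_{gx}=g\gamma_x$ for $g\in\Lambda$. Since the action is proper, there is a finite symmetric set $E\subset\Lambda$ such that for all $x,y\in X$,
\begin{equation}
\label{eq:E}
\gamma_{f^{\pm1}x}\in\varphi^{\pm1}(\gamma_x)E,\qquad\text{and}\qquad\gamma_x^{-1}\gamma_y\in E\ \text{ if } d(x,y)\leq1.
\end{equation}
As $X$ is connected, $E$ generates $\Lambda$. We write $|\gamma|$ for the corresponding word length.

\begin{definition}
A function $\ell:\Lambda\to\R$ is \emph{slow} if $\ell(\gamma\gamma')\leq\ell(\gamma)+\ell(\gamma')$ for all $\gamma,\gamma'$, and if for every $\gamma\in\Lambda$ and $\varepsilon>0$ we have $\ell(\varphi^n(\gamma))\leq e^{\varepsilon|n|}$ for all but finitely many $n\in\Z$. The block is \emph{slow} if the word length is slow.
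\end{definition}

On a slow block, every subadditive function is slow. The main point of the next result is that the constant $3$ does not depend on $F$.

\begin{prop}
\label{prop:insertion}
Let $\ell$ be a slow function on $\Lambda$ and $F\subset\Lambda$ a finite set. There exist $\alpha,\beta\in\Lambda$ such that
\[
\ell(\alpha\gamma\beta)\leq\ell(\alpha)+\ell(\beta)+3\qquad\text{for all }\gamma\in F.
\]
\end{prop}
\begin{proof}
Let $r$ be the diameter of $D\cup FD$ and choose $\varepsilon>0$ with $\varepsilon L(r)\leq\frac12$.

Take $y\in X^u(o)$ and let $n\geq0$ be minimal with $d^u(o,y)\leq\lambda^n$. Then $\gamma_{f^{-n}y}\in E$, and (\ref{eq:E}) gives $\gamma_y\in\varphi^n(E)\varphi^{n-1}(E)\cdots E$. As $\ell$ is slow, $\ell(\gamma_y)$ is bounded above by a subexponential function of $n$. So the function $\ell(\gamma_y)-\varepsilon d^u(o,y)$ is bounded above on $X^u(o)$. Fix a point $y$ where it is within $1$ of its supremum. The triangle inequality gives
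\begin{equation}
\label{eq:extremalu}
\ell(\gamma_w)\leq\ell(\gamma_y)+1+\varepsilon d^u(y,w)\qquad\text{for all }w\in X^u(o).
\end{equation}
In the same way we find $y'\in X^s(o)$ with
\begin{equation}
\label{eq:extremals}
\ell(\gamma_{w'}^{-1})\leq\ell(\gamma_{y'}^{-1})+1+\varepsilon d^s(y',w')\qquad\text{for all }w'\in X^s(o).
\end{equation}
Put $\alpha=\gamma_y$ and $\beta=\gamma_{y'}^{-1}$.

Let $\gamma\in F$ and $g=\alpha\gamma\beta$. Since $y\in\alpha D$ and $gy'\in\alpha\gamma D$, we have $d(y,gy')\leq r$. Let $w=[y,gy']$ and $w'=g^{-1}w$. Then $w\in X^u(o)$ and $w'\in X^s(o)$, and both $d^u(y,w)$ and $d^s(y',w')$ are at most $L(r)$. From $\gamma_w=g\gamma_{w'}$ we get $\ell(g)\leq\ell(\gamma_w)+\ell(\gamma_{w'}^{-1})$. Adding (\ref{eq:extremalu}) and (\ref{eq:extremals}) finishes the proof.
\end{proof}

We apply this to three kinds of functions.

\begin{cor}
\label{cor:slow}
Let $(X,\Lambda)$ be a block.
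\begin{enumerate}[label=(\roman*)]
\item Let $\sigma:\Lambda\to\GL_m(k)$ be a representation. If the block is slow, or if $\sigma$ extends to $\Lambda\rtimes_\varphi\Z$, then $\sigma(\Lambda)$ is virtually unipotent.
\item The linear map induced by $\varphi$ on $\Lambda^{\mathrm{ab}}\otimes\R$ has no eigenvalue of absolute value $1$.
\item If the block is slow, then $\Lambda$ has no non-elementary action on a hyperbolic space.
\end{enumerate}
\end{cor}
\begin{proof}
For (i), by Lemma \ref{lem:burnside} it suffices to show that all eigenvalues are roots of unity. Suppose that $\sigma(\gamma_0)$ has an eigenvalue $z$ of infinite order. We may assume that $k$ is finitely generated, that it contains $z$, and that the extension of $\sigma$, if given, is defined over $k$. By Lemma \ref{lem:tits} we may replace $k$ by a local field $\K$ with $|z|\neq1$. Inverting $\gamma_0$ if necessary, we have $|z|>1$.

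Let $\sigma'$ be an irreducible subquotient of $\sigma$ over $\K$ on which $\gamma_0$ has the eigenvalue $z$, and put $\ell=\log\|\sigma'(\cdot)\|$ for an operator norm. This function is subadditive, so it is slow if the block is slow. If $\sigma$ extends, then $\sigma(\varphi^n(\gamma))=T^n\sigma(\gamma)T^{-n}$ for some matrix $T$. In that case $\ell(\varphi^n(\gamma))\leq C_\gamma(1+|n|)$, and $\ell$ is slow again.

Apply Proposition \ref{prop:insertion} to an increasing sequence of finite sets exhausting $\Lambda$, which gives elements $\alpha_j$ and $\beta_j$. Divide each of the matrices $\sigma'(\alpha_j)$ and $\sigma'(\beta_j)$ by one of its entries of largest absolute value. Since $\K$ is locally compact, along a subsequence the resulting matrices converge to non-zero matrices $P$ and $Q$. In the limit, $\|P\sigma'(\gamma)Q\|$ is bounded independently of $\gamma\in\Lambda$. So there are a non-zero functional $\xi$ and a non-zero vector $v$ for which $\xi(\sigma'(\gamma)v)$ is bounded on $\Lambda$. By irreducibility, the translates of $v$ span the space and the translates of $\xi$ span its dual. Hence all matrix coefficients of $\sigma'$ are bounded, which contradicts $|z|>1$.

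For (ii), an eigenvalue $z$ with $|z|=1$ gives a non-zero homomorphism $\chi:\Lambda\to\C$ with $\chi\circ\varphi=z\chi$. Its real and imaginary parts are slow. By Proposition \ref{prop:insertion} these homomorphisms are bounded above by $3$, so they vanish, a contradiction.

Part (iii) holds because Lemma \ref{lem:hyperbolic} and Proposition \ref{prop:insertion} are incompatible.
\end{proof}

\section{Invariant metrics on the space of stable leaves}
\label{sec:metrics}

We now turn to blocks that are not slow, and show that their groups are virtually indicable. The tool is the following notion.

\begin{definition}
A \emph{homogeneous pseudo-metric} on a block $(X,\Lambda)$ is a continuous $\Lambda$-invariant pseudo-metric $\rho\neq0$ on $X$ such that $\rho(fx,fy)=\kappa\rho(x,y)$ for some constant $\kappa>1$.
\end{definition}

By cocompactness, such a $\rho$ is uniformly continuous. Since $\rho(x,y)=\kappa^{-n}\rho(f^nx,f^ny)$, it vanishes on pairs of points in the same stable leaf.

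Let $\hr(x,y)$ be the infimum of the $\rho$-diameters of the paths in $X$ from $x$ to $y$. This is a $\Lambda$-invariant pseudo-metric with $\hr\geq\rho$. It is continuous because nearby points are joined by small paths. So $\hr$ is again a homogeneous pseudo-metric, with the same $\kappa$. We denote by $Y$ the completion of the metric space associated to $(X,\hr)$, and we use the same name for a point of $X$ and its image in $Y$. The group $\Lambda$ acts on $Y$ by isometries, and $f$ acts as a similarity of ratio $\kappa$ fixing $o$. Let $H$ be the closure of the image of $\Lambda$ in $\Isom(Y)$.

\begin{prop}
\label{prop:lie}
The group $H$ is a Lie group with finitely many components, and its identity component $H^0$ acts transitively on $Y$.
\end{prop}
\begin{proof}
Let $R_0=\sup_{x\in D}\hr(o,x)$. For $x\in X$ and $\gamma=\gamma_{f^nx}$ we have $\hr(x,\varphi^{-n}(\gamma)o)\leq\kappa^{-n}R_0$. So the orbit $\Lambda o$ is dense in $Y$.

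Next we bound the size of separated sets. Let $r\geq1$ and let $z_1,\ldots,z_k\in X$ satisfy $\hr(o,z_i)\leq r$ and $\hr(z_i,z_j)\geq1$ for $i\neq j$. We copy this configuration into the unstable leaf of an arbitrary point $x\in X$ by putting
\[
T_i(x)=[x,\gamma_xz_i]\in X^u(x).
\]
Since $\hr$ is invariant and vanishes along stable leaves, we have
\[
\hr(T_ix,T_jx)\geq1\quad(i\neq j),\qquad\hr(x,T_ix)\leq r':=r+R_0,\qquad d^u(x,T_ix)\leq L_0.
\]
Here $L_0\geq1$ comes from Lemma \ref{lem:standard}(i). It depends on the points $z_i$, but not on $x$. Let $m$ be the least integer with $\kappa^m\geq4r'+1$, and for a word $w=(i_1,\ldots,i_n)$ in the letters $1,\ldots,k$ put
\[
x_w=T_{i_n}f^m\,T_{i_{n-1}}f^m\cdots T_{i_2}f^m\,T_{i_1}(o)\in X^u(o).
\]
Then $d^u(o,x_w)\leq L_0n\mu^{mn}$. We claim that $\hr(x_w,x_{w'})\geq\frac12$ for distinct words of length $n$. If they differ only in the last letter, the distance is at least $1$. Otherwise, by induction on $n$, it is at least $\frac12\kappa^m-2r'\geq\frac12$.

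By uniform continuity, the $k^n$ points $x_w$ are $\eta$-separated for $d^u$, where $\eta>0$ does not depend on $n$. Lemma \ref{lem:standard}(ii) gives
\[
k^n\leq C_\eta\,(L_0n\mu^{mn})^q.
\]
Taking $n$-th roots and letting $n\to\infty$ removes the uncontrolled constant $L_0$, and we obtain $k\leq\mu^{mq}$. By the choice of $m$ this means $k\leq Cr^{q'}$, where $q'=q\log\mu/\log\kappa$ and $C$ is independent of $r$. After rescaling by a power of $f$, we conclude that for $0<\varepsilon\leq r$ the ball of radius $r$ around $o$ in $Y$ is covered by at most $C'(r/\varepsilon)^{q'}$ balls of radius $\varepsilon$. So closed balls in $Y$ are compact, and $Y$ has finite Hausdorff dimension. Hence it has finite topological dimension.

If $\hr(x,y)<r$, then $x$ and $y$ are joined by a path of $\rho$-diameter less than $r$, and this path stays in the open $\hr$-ball of radius $r$ around $x$. So the open balls of $(X,\hr)$ are connected. They are dense in the corresponding open balls of $Y$, which are therefore connected too. Thus $Y$ is connected and locally connected.

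By the Arzel\`a--Ascoli theorem and the density of $\Lambda o$, the group $H$ acts transitively on $Y$ with compact stabilizers. It is a closed subgroup of $\Isom(Y)$, so it is a Lie group by Theorem \ref{thm:mz}. The orbits of $H^0$ are open and $Y$ is connected, so $H^0$ acts transitively. Then $H$ is the product of $H^0$ and a compact stabilizer, so it has finitely many components.
\end{proof}

Exponential growth of the word length provides a homogeneous pseudo-metric, which leads to the main result of this section.

\begin{prop}
\label{prop:indicable}
If the block $(X,\Lambda)$ is not slow, then $\Lambda$ is virtually indicable.
\end{prop}
\begin{proof}
The numbers $m_n=\max_{c\in E}|\varphi^n(c)|$ are submultiplicative, so $a=\lim_{n\to\infty}\frac1n\log m_n$ exists and $m_n\geq e^{an}$ for $n\geq0$. Replacing $f$ by $f^{-1}$ if necessary, we may assume that $a>0$. For $t>a$ put
\[
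\nu_t(\gamma)=\sum_{n\geq0}e^{-tn}|\varphi^n(\gamma)|,\qquad Z_t=\sum_{c\in E}\nu_t(c).
\]
Then $Z_t\to\infty$ as $t$ decreases to $a$, and $\nu_t(\gamma)/Z_t\leq|\gamma|$. Along a suitable sequence of such $t$, the functions $\nu_t/Z_t$ converge pointwise to a symmetric subadditive function $\nu\geq0$ with $\nu(1)=0$ and $\sum_{c\in E}\nu(c)=1$. The identity $\nu_t(\gamma)=|\gamma|+e^{-t}\nu_t(\varphi(\gamma))$ shows that $\nu\circ\varphi=\kappa\nu$ with $\kappa=e^a$.

Consider the $\Lambda$-invariant pseudo-metrics
\[
\rho_n(x,y)=\kappa^{-n}\,\nu\big(\gamma_{f^nx}^{-1}\gamma_{f^ny}\big)
\]
on $X$. By (\ref{eq:E}) we have $|\rho_{n+1}-\rho_n|\leq2\kappa^{-n-1}$, so they converge to a pseudo-metric $\rho$ with $\rho(fx,fy)=\kappa\rho(x,y)$. It is non-zero since $\rho(o,\gamma o)=\nu(\gamma)$. It is continuous since $d(f^nx,f^ny)\leq1$ implies $\rho(x,y)\leq\kappa^{-n}(1+\frac{2}{\kappa-1})$. So $\rho$ is homogeneous, and Proposition \ref{prop:lie} applies.

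Conjugation by the similarity $f$ is an automorphism of the Lie group $H$ compatible with $\varphi$. Hence the adjoint representation of $\Lambda$ on the Lie algebra of $H$ extends to $\Lambda\rtimes_\varphi\Z$. By Corollary \ref{cor:slow}(i), the group $\Ad(\Lambda)$ is virtually nilpotent. If it is infinite, we are done. If it is finite, then a subgroup of finite index in $\Lambda$ maps into the center of $H^0$. Its image is a finitely generated abelian group. This image is infinite, because $\Lambda o$ is dense in the connected space $Y$, which has more than one point. So $\Lambda$ is virtually indicable in this case as well.
\end{proof}

\section{Fibers over nilpotent quotients}
\label{sec:fibers}

In this section we map a block to a nilpotent Lie group. We show that the dimension of this group is bounded, and that in the abelian case the fiber is again a block.

Let $(X,\Lambda)$ be a block and $N$ a simply connected nilpotent Lie group. Suppose that $\theta:\Lambda\to N$ is a homomorphism onto a lattice, and that $A$ is a hyperbolic automorphism of $N$ with $\theta\circ\varphi=A\circ\theta$. Let $N^u$ and $N^s$ be the closed subgroups expanded and contracted by $A$. Multiplication gives homeomorphisms from $N^u\times N^s$ and from $N^s\times N^u$ to $N$. So $gN^u\cap hN^s$ is a single point, depending continuously on $g$ and $h$.

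The map in the next lemma is the semiconjugacy of Franks \cite{franks}. We recall its construction because $X$ need not be a manifold.

\begin{lemma}
\label{lem:franks}
There is a continuous surjection $\pi:X\to N$ with $\pi(o)=1$, $\pi(\gamma x)=\theta(\gamma)\pi(x)$, $\pi\circ f=A\circ\pi$ and
\begin{equation}
\label{eq:bracket}
\{\pi([x,y])\}=\pi(x)N^u\cap\pi(y)N^s.
\end{equation}
Moreover, for every compact $B\subset N^u$ there is a constant $L_B$ with the following lifting property: for all $x\in X$ and $b\in B$, some $y\in X^u(x)$ satisfies $d^u(x,y)\leq L_B$ and $\pi(y)=\pi(x)b$. The same holds for $N^s$ and the stable leaves.
\end{lemma}
\begin{proof}
We first show that for every compact $K\subset N$ there is a compact $K'$ such that each sequence $(g_n)_{n\in\Z}$ with $g_{n+1}\in A(g_n)K$ satisfies $g_n\in A^n(g)K'$ for some $g\in N$. If $N$ is abelian, this follows by summing geometric series in $N^u$ and $N^s$. In general, induction on the nilpotency class lets us write $g_n=A^n(g')z_nk_n$, with $z_n$ central and $k_n$ in a compact set depending only on $K$. Then $z_{n+1}A(z_n)^{-1}$ also lies in a compact set depending only on $K$. Applying the abelian case to the center proves the claim. By hyperbolicity, $g$ is the only element for which the sequence $A^n(g)^{-1}g_n$ is bounded.

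By (\ref{eq:E}) this applies to $g_n=\theta(\gamma_{f^nx})$, and we put $\pi(x)=g$. Uniqueness gives $\pi(o)=1$ and the two equivariance properties. If $x_i\to x$, then the points $\pi(x_i)$ are bounded, and for each $n$ we eventually have $\gamma_{f^nx_i}\in\gamma_{f^nx}E$. So by uniqueness every limit point of the $\pi(x_i)$ equals $\pi(x)$. Hence $\pi$ is continuous. By cocompactness it is uniformly continuous for a left invariant metric on $N$. It follows that $A^{-n}(\pi(x)^{-1}\pi(y))\to1$ when $y\in X^u(x)$, so $\pi(y)\in\pi(x)N^u$. The same argument for stable leaves gives (\ref{eq:bracket}).

The image $\pi(X)=\theta(\Lambda)\pi(\overline D)$ is closed, is invariant under $A^{\pm1}$ and contains the lattice $\theta(\Lambda)$. Choose a compact set $B_0$ such that every translate $hB_0$ meets this lattice. For $g\in N$ and $n\geq0$, the set $\pi(X)$ then contains points $g_n^+\in gA^{-n}(B_0)$ and $g_n^-\in gA^n(B_0)$. We have $g_n^+N^s=gu_nN^s$ and $g_n^-N^u=gs_nN^u$, where $u_n\in N^u$ and $s_n\in N^s$ tend to $1$. The intersection point of these two cosets lies in $\pi(X)$ by (\ref{eq:bracket}), and it tends to $g$. So $\pi$ is surjective.

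Finally, let $x\in X$ and $b\in B$, and choose $z\in X$ with $\pi(z)=\pi(x)b$. The element $\theta(\gamma_x^{-1}\gamma_z)$ lies in a finite set depending only on $B$. After translating $z$ by an element of $\ker\theta$, the same is true of $\gamma_x^{-1}\gamma_z$, so $d(x,z)$ is bounded in terms of $B$. The point $y=[x,z]$ has the required properties by Lemma \ref{lem:standard}(i) and (\ref{eq:bracket}).
\end{proof}

The lifting property bounds the dimension of $N$ in terms of the number $q$ from Lemma \ref{lem:standard}.

\begin{prop}
\label{prop:dimension}
We have $\dim N\leq2q$.
\end{prop}
\begin{proof}
Give $N^u$ a left invariant Riemannian metric, with closed unit ball $B$. For a positive integer $r$, each point of the ball of radius $r$ is a product of $r$ elements of $B$. By Lemma \ref{lem:franks} it is the image of a point $y\in X^u(o)$ with $d^u(o,y)\leq L_Br$. The degree of volume growth of $N^u$ is at least $\dim N^u$, see \cite{guivarch}. So this ball contains a $1$-separated set of at least $cr^{\dim N^u}$ points, for some $c>0$. By uniform continuity of $\pi$, their lifts are $\eta$-separated for some $\eta>0$ independent of $r$. Lemma \ref{lem:standard}(ii) gives $\dim N^u\leq q$, and in the same way $\dim N^s\leq q$.
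\end{proof}

Now suppose that $V=\Lambda^{\mathrm{ab}}\otimes\R$ is non-zero, and let $\theta:\Lambda\to V$ be the natural map. The automorphism $A$ induced by $\varphi$ is hyperbolic by Corollary \ref{cor:slow}(ii), so Lemma \ref{lem:franks} gives a map $\pi:X\to V=V^u\oplus V^s$. Both summands are non-zero since $\det A=\pm1$.

\begin{prop}
\label{prop:fiber}
The pair $(X',\Lambda')=(\pi^{-1}(0),\ker\theta)$ is a block. In particular, $\ker\theta$ is finitely generated.
\end{prop}
\begin{proof}
Property (B1) follows from Lemma \ref{lem:franks}. For $x\in X'$ the element $\theta(\gamma_x)$ lies in a fixed finite set, which gives (B2). By symmetry it remains to prove (B3) for unstable leaves. We proceed in three steps.

\emph{Step 1: paths close to the fiber.} Choose $\kappa>1$ and a norm on $V^u$ for which $\|A^{-1}\|\leq\kappa^{-1}$, and put
\[
\omega(v)=\sup_{n\in\Z}\ \kappa^{-n}\min\{1,\|A^nv\|\}.
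\]
This function is symmetric and subadditive, with $\omega(Av)=\kappa\omega(v)$. For every $j\in\Z$ it satisfies
\[
\min\{1,\|v\|\}\leq\omega(v)\leq\kappa^{-j}\max\{1,\|A^jv\|\}.
\]
So it defines a complete invariant metric on $V^u$ inducing the usual topology. Let $p:X\to V^u$ be $\pi$ followed by the projection along $V^s$. Then $\rho(x,y)=\omega(p(x)-p(y))$ is a homogeneous pseudo-metric on $(X,\Lambda)$. Let $Y$ and $H$ be as in Section \ref{sec:metrics}.

Since $\rho\leq\hr$, the map $p$ extends to a $1$-Lipschitz surjection $p:Y\to V^u$. For $h\in H$, the difference $\tau(h)=p(hy)-p(y)$ does not depend on $y\in Y$, because this holds on the dense image of $\Lambda$. By Proposition \ref{prop:lie}, the map $\tau:H^0\to V^u$ is a continuous surjective homomorphism of Lie groups, and the fibers of $p$ in $Y$ are the orbits of its kernel. This kernel is connected, because $H^0$ is connected and $V^u$ is simply connected. So the fibers of $p$ in $Y$ are path connected.

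Let $x,y\in X'$ lie on the same unstable leaf, and let $\eta>0$. Approximating a path from $x$ to $y$ in the fiber of $Y$ over $0$, we find points $x=x_0,\ldots,x_k=y$ of $X$ with $\omega(p(x_i))<\eta$ and $\hr(x_i,x_{i+1})<\eta$. By the definition of $\hr$, there is then a path $c$ in $X$ from $x$ to $y$ on which $\omega\circ p<2\eta$. The path $t\mapsto[x,c(t)]$ has the same endpoints and the same values of $p$. It lies in $X^u(x)$, where $\pi=p$. We conclude that $x$ and $y$ are joined by a path in $X^u(x)$ whose image under $\pi$ lies in any prescribed neighborhood of $0$ in $V^u$.

\emph{Step 2: chains in the fiber.} Let $B$ be the closed unit ball of $V^u$. Given $\varepsilon>0$, choose $n\geq0$ with $\lambda^{-n}L_B<\varepsilon$, and take the path of Step 1 with image in $A^{-n}(B)$. For a point $z$ of this path, apply the lifting property to $f^nz$ and $b=-A^n\pi(z)$, and then apply $f^{-n}$. This gives a point of $X'\cap W^u(x)$ at $d^u$-distance less than $\varepsilon$ from $z$. Hence $x$ and $y$ are joined by finite chains in $X'\cap W^u(x)$ with arbitrarily small steps.

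Choose $\varepsilon_0>0$ with $L(\varepsilon_0)\leq\mu^{-1}$. Let $P$ be the set of pairs $(x,y)\in X'\times X'$ with $y\in W^u(x)$ and $d(x,y)\leq1$. It is compact modulo $\Lambda'$. For $(x,y)\in P$, take a chain $x=x_0,\ldots,x_k=y$ in $X'\cap W^u(x)$ with $d(x_i,x_{i+1})<\varepsilon_0$. If $(x',y')\in P$ is close enough to $(x,y)$, then
\[
x',\ [x',x_1],\ \ldots,\ [x',x_{k-1}],\ y'
\]
is a chain of the same kind, by continuity of the bracket. Compactness therefore gives an integer $k_0\geq2$ with the following property. Any two points of $X'$ on the same unstable leaf at $d^u$-distance at most $1$ are joined, in the intersection of $X'$ with that leaf, by a chain of $k_0$ steps, each of $d^u$-length at most $\mu^{-1}$.

\emph{Step 3: paths in the fiber.} Let $x,y$ be such a pair. We construct chains $c_n$ from $x$ to $y$ in $X'\cap W^u(x)$, with $k_0^n$ steps, whose consecutive points $a,b$ satisfy $d^u(f^na,f^nb)\leq1$. The chain $c_0$ is $x,y$. To obtain $c_{n+1}$, join each pair $f^na,f^nb$ by a chain from Step 2 and apply $f^{-n}$. The steps of $c_n$ have length at most $\lambda^{-n}$, so all points ever inserted between $a$ and $b$ lie within $k_0\lambda^{-n}/(\lambda-1)$ of $a$. Parametrize $c_n$ by the multiples of $k_0^{-n}$ in $[0,1]$. Together the chains define a uniformly continuous map on a dense subset of $[0,1]$. It extends to a path in the closed set $X'\cap W^u(x)$, of diameter at most $2k_0/(\lambda-1)$. This proves (B3).
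\end{proof}

\section{Classification under global product structure}
\label{sec:main}

We now combine the previous sections to prove the following theorem. In (iv), we write $\|c\|$ for the least length of a loop freely homotopic to $c$. In (v), the unstable leaves are called \emph{polynomially distorted} if $d^u(x,y)$ is bounded by a fixed polynomial in $d(x,y)$ for all $x\in\tM$ and $y\in W^u(x)$, and likewise for the stable leaves.

\begin{theorem}
\label{thm:main}
Let $f$ be an Anosov diffeomorphism of a closed connected manifold $M$ with global product structure. The following are equivalent.
\begin{enumerate}[label=(\roman*)]
\item The map $f$ is topologically conjugate to a hyperbolic affine map of an infra-nilmanifold.
\item The group $\pi_1(M)$ is linear over some field.
\item Every non-trivial finitely generated subgroup of $\pi_1(M)$ has a representation with infinite image or a non-elementary action on a hyperbolic space.
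\item Every loop $c$ that is not null-homotopic satisfies $\limsup_{|n|\to\infty}\frac1{|n|}\log\|f^n\circ c\|>0$.
\item The stable leaves or the unstable leaves are polynomially distorted.
\end{enumerate}
\end{theorem}

Algebraic Anosov diffeomorphisms have global product structure. So an arbitrary Anosov diffeomorphism is algebraic if and only if it has global product structure and $\pi_1(M)$ is linear. Condition (iii) also covers, for instance, all locally indicable groups.

We first describe the fundamental group without any extra hypothesis, and then deduce the theorem.

\subsection{The structure of the fundamental group}

\begin{theorem}
\label{thm:structure}
Let $f$ be an Anosov diffeomorphism of a closed connected manifold $M$ with global product structure. Then $\Gamma=\pi_1(M)$ has a finitely generated characteristic subgroup $\Lambda$ such that $\Gamma/\Lambda$ is virtually nilpotent and the following hold.
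\begin{enumerate}[label=(\alph*)]
\item Every representation of $\Lambda$, over any field, has finite image.
\item The group $\Lambda$ has no non-elementary action on a hyperbolic space.
\item For each $\gamma\in\Lambda$, the word length of $\varphi^n(\gamma)$ in $\Lambda$ grows subexponentially in $|n|$.
\end{enumerate}
\end{theorem}
\begin{proof}
We construct blocks $(X_k,\Lambda_k)$ with $\Lambda_k$ characteristic in $\Gamma$, starting from $(\tM,\Gamma)$. Suppose that $\Lambda_k$ is virtually indicable. As it is finitely generated, it has a characteristic subgroup $\Lambda_k^*$ of finite index with infinite abelianization. Proposition \ref{prop:fiber}, applied to $(X_k,\Lambda_k^*)$, gives the next block $(X_{k+1},\Lambda_{k+1})$. The group $\Lambda_{k+1}$ is characteristic in $\Lambda_k^*$, and $\Lambda_k^*/\Lambda_{k+1}$ is free abelian of finite positive rank.

For each $k$ that we reach, the quotient $Q=\Gamma/\Lambda_k$ is virtually polycyclic, of Hirsch length at least $k$. The group $Q\rtimes_\varphi\Z$ is virtually polycyclic too, so it has a faithful representation. Corollary \ref{cor:slow}(i), applied to the block $(\tM,\Gamma)$, shows that $Q$ is virtually nilpotent.

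Choose a characteristic torsion-free nilpotent subgroup $Q'$ of finite index in $Q$, with preimage $\Gamma'\leq\Gamma$. It is a lattice in its Mal'cev completion $N$, and $\varphi$ induces an automorphism $A$ of $N$. The images of the groups $\Lambda_i\cap\Gamma'$ form a $\varphi$-invariant normal series of $Q'$. Its factors are subgroups of finite index in the groups $\Lambda_i/\Lambda_{i+1}$. So the eigenvalues of $A$ on the Lie algebra of $N$ are those of $\varphi$ on the spaces $(\Lambda_i^*/\Lambda_{i+1})\otimes\R$ for $i<k$. By Corollary \ref{cor:slow}(ii), the automorphism $A$ is hyperbolic. Proposition \ref{prop:dimension}, applied to the block $(\tM,\Gamma')$, now gives $k\leq\dim N\leq2q$.

Hence the construction stops, at a block $(X,\Lambda)$ for which $\Gamma/\Lambda$ is virtually nilpotent and $\Lambda$ is not virtually indicable. By Proposition \ref{prop:indicable} this block is slow, which is (c). Corollary \ref{cor:slow}(iii) gives (b). By Corollary \ref{cor:slow}(i), the image of any representation of $\Lambda$ is virtually nilpotent. Since $\Lambda$ is finitely generated and not virtually indicable, this image is finite, which is (a).
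\end{proof}

This gives obstructions in terms of $\Gamma$ itself. In particular, it contains the theorem of \cite{zhang}.

\begin{cor}
If $M$ carries an Anosov diffeomorphism with global product structure, then every representation of $\pi_1(M)$ has virtually nilpotent image, and $\pi_1(M)$ has no non-elementary action on a hyperbolic space.
\end{cor}
\begin{proof}
The image of a representation of $\Gamma$ has a finite normal subgroup, the image of $\Lambda$, with virtually nilpotent quotient. The centralizer of this subgroup has finite index and is a central extension of a virtually nilpotent group. So the image is virtually nilpotent.

Given a non-elementary action, ping-pong provides a free subgroup of rank two in $\Gamma$ whose orbit map is a quasi-isometric embedding. As $\Gamma/\Lambda$ is virtually nilpotent, $\Lambda$ meets this free group in a non-trivial normal subgroup. The latter acts non-elementarily, contradicting (b).
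\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

Conditions (ii)--(v) do not change when $f$ is replaced by an iterate. Let $\Lambda$ be as in Theorem \ref{thm:structure}. If $\Lambda$ is trivial, then $\Gamma$ is virtually nilpotent, and Theorem \ref{thm:bm} applied to the original diffeomorphism gives (i). So to prove (i), it suffices to show that $\Lambda$ is trivial.

Since $\Gamma$ is torsion-free, (ii) implies (iii). By (a) and (b), condition (iii) forces $\Lambda$ to be trivial. By (c), so does condition (iv).

Assume (v), by symmetry for the unstable leaves. Let $\gamma\in\Lambda$ and $y=[o,\gamma o]$. For $n\geq0$ we have
\[
d(o,f^ny)\leq d(o,\varphi^n(\gamma)o)+\lambda^{-n}d^s(\gamma o,y),
\]
which grows subexponentially by (c). On the other hand, $d^u(o,f^ny)\geq\lambda^nd^u(o,y)$. Polynomial distortion thus forces $y=o$, that is, $\gamma o\in W^s(o)$. Then $\varphi^n(\gamma)o=f^n(\gamma o)$ tends to $o$, and so $\gamma=1$.

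Conversely, assume (i). Then $\Gamma$ is virtually polycyclic, which gives (ii) and hence (iii). Condition (v) follows from \cite[Theorem 1.1]{ham}, which states in particular that for an algebraic Anosov diffeomorphism the function $L$ can be taken to be a polynomial for large $r$.

It remains to deduce (iv). We already know that $\Lambda$ is trivial. So the proof of Theorem \ref{thm:structure} gives a characteristic subgroup $\Gamma'$ of finite index that is a lattice in a nilpotent Lie group $N$, on which $\varphi$ induces a hyperbolic automorphism $A$. Let $\gamma\neq1$ and choose $m\geq1$ with $\gamma^m\in\Gamma'$. Let $N_i$ be the last term of the lower central series of $N$ containing $\gamma^m$, and let $v\neq0$ be the image of $\gamma^m$ in the vector space $N_i/N_{i+1}$. The group $\Gamma$ acts on this space by conjugation through a finite group. So the image of any conjugate of $\varphi^n(\gamma^m)$ has norm comparable to that of $A^nv$, which grows exponentially as $n\to+\infty$ or as $n\to-\infty$. This norm is bounded by a polynomial in the word length of the conjugate. Hence the least length of a conjugate of $\varphi^n(\gamma^m)$ grows exponentially in one direction. The same then holds for $\varphi^n(\gamma)$, which proves (iv). \qed

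\end{document}
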